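\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\id}{\operatorname{id}}
\newcommand\enu[1]{\smallskip\newline\makebox[8mm][l]{\rm(#1)}}

\begin{document}

\title[Injective factors and solvable groups]{Affine Hecke pairs and
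the realization of injective factors by solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine which factors are generated by the regular
representation of a second countable amenable locally compact group:
they are exactly the injective factors with separable predual other
than the matrix algebras $\operatorname{Mat}_n(\C)$, $n\ge2$. The
group can always be chosen totally disconnected and solvable of
derived length at most three. More generally, such groups realize
every injective von Neumann algebra with separable predual that has
no finite and no type~I summand. It follows that every injective
factor of type~III is generated by the Hecke algebra of a pair of
countable solvable groups. The groups are affine groups of restricted
products of spaces of polynomials over local fields, and the flow of
weights is encoded in the choice of lattices in these spaces.
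\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a second countable locally compact group and let $L(G)$ be
the von Neumann algebra generated by its left regular representation.
If $G$ is amenable, then $L(G)$ is injective. Injective factors were
classified by Connes~\cite{con}, Krieger~\cite{kri} and
Haagerup~\cite{haa}. Besides the semifinite ones, and one factor of
type III$_\lambda$ for each $0<\lambda\le1$, there is one factor of
type III$_0$ for every conjugacy class of properly ergodic flows.
Which members of this list are group algebras? A nontrivial discrete
group can only give the factor of type II$_1$, and for connected
groups $L(G)$ is semifinite by a theorem of Dixmier~\cite{dix}. The
classical examples of type~III come from affine groups. Building on
an example of Godement, Sutherland~\cite{sut} obtained group factors
of all types III$_\lambda$, $0\le\lambda\le1$, and
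Blackadar~\cite{bla} analysed restricted products of $ax+b$ groups
over local fields. The latter construction is behind the Bost-Connes
system~\cite{bos-con}, and it was taken up again
in~\cite{boc-zah,vae}; a recent account of the known group factors is
given in~\cite{mor}.

In type III$_0$ these works produce particular families of factors. A
restricted product of groups whose algebras are factors of type~I
gives an infinite tensor product of such factors, and by a theorem of
Connes and Woods~\cite{con-woo} its flow of weights is approximately
transitive, which is a strong restriction. To our knowledge it has
remained open whether being a group algebra imposes any condition on
the flow of weights. For crossed products by nonsingular Bernoulli
actions of $\Z$, Berendschot and Vaes~\cite{ber-vae} showed that
there is such a condition. We prove that for group algebras there is
none, even among solvable groups. This settles the realization
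problem for factors.

Our approach comes from the work of Laca, Larsen and
Neshveyev~\cite{LLN} on the Hecke algebra of the affine group of
$2\times2$ matrices. They complete the Hecke pair to a semidirect
product and, by a Fourier transform, present the Hecke algebra as a
corner in the crossed product by a linear action. The relevant
measures live on the matrices with nonzero determinant at every
prime. One can therefore work with finitely many primes at a time,
where the space is homogeneous, and pass to the limit. We keep this
scheme but change the linear action. The matrices are replaced by
pairs $(\xi,y)$ consisting of a vector and a homogeneous polynomial,
and the determinant by the value $y(\xi)$. Two features are new. A
suitable lattice of polynomials makes the typical valuation of
$y(\xi)$ an arbitrary function of the direction of $\xi$ over the
residue field. Moreover, consecutive local components share a
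variable, so that the algebra no longer splits into a tensor product.
Together they allow us to build any real cocycle over the dyadic
odometer into the modular function of a group.

The paper is arranged as follows. In Section~\ref{semidirect} we
describe the algebras of affine groups and Hecke pairs, and reduce
the problem to finding a linear action and a character with a given
Mackey range. In Section~\ref{models} we show that every flow is the
Mackey range of a sum of functions of neighbouring coordinates,
Proposition~\ref{model}. This is a variant of known descriptions of
amenable actions~\cite{ell-gio,aeg,gol-sin}.
Section~\ref{polynomials} contains the construction of the linear
action. Its Mackey range is computed in Section~\ref{realization},
where we obtain the realization of injective algebras,
Theorem~\ref{algebras}, the characterization of the factors of
amenable groups, Theorem~\ref{factors}, and the consequence for Hecke
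algebras, Corollary~\ref{hecke}.

\bigskip

\section{Von Neumann algebras from semidirect products}
\label{semidirect}

Throughout, locally compact groups are second countable, von Neumann
algebras are nonzero and have separable predual, and measure spaces
are standard. Null sets are ignored.

\subsection{Affine groups and their Hecke algebras}\label{affine}
Let $W$ be a locally compact abelian group, and let $\Lambda$ be a
countable group acting on $W$ by continuous automorphisms. Then
$\Lambda$ acts on the dual group $V=\widehat W$, and we can form
$G=V\rtimes\Lambda$, with $V$ as an open subgroup. Since
$L(G)\cong L(V)\rtimes\Lambda$, the Fourier transform gives
\begin{equation}\label{fourier}
L(G)\cong L^\infty(W)\rtimes\Lambda,
\end{equation}
where $W$ carries its Haar measure.

Suppose that $W$ has a compact open subgroup $W^0$ such that $W/W^0$
is a torsion group. The annihilator $K$ of $W^0$ is an open profinite
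subgroup of $V$, so $G$ is totally disconnected. Choose a countable
dense $\Lambda$-invariant subgroup $V'$ of $V$ and put
$$
(P,P_0)=(V'\rtimes\Lambda,\ V'\cap K).
$$
As $P$ is dense in $G$ and $P\cap K=P_0$, this is a Hecke pair with
completion $(G,K)$. Let $p_K\in L(G)$ be the projection defined
by~$K$. The regular representation of the Hecke algebra on
$\ell^2(P_0\backslash P)$ is equivalent to the representation of
$p_KC_c(G)p_K$ on $p_KL^2(G)$, see~\cite{tza}
and~\cite[Section~2.1]{LLN}. So the von Neumann algebra it generates
is
\begin{equation}\label{corner}
L(P,P_0)\cong p_KL(G)p_K\cong
1_{W^0}(L^\infty(W)\rtimes\Lambda)1_{W^0}.
\end{equation}

\subsection{Flows and Mackey ranges}
By a \emph{flow} we mean a continuous action of $\R$ on an abelian
von Neumann algebra or, equivalently, a nonsingular Borel action of
$\R$ on a probability space. We do not assume ergodicity.

Let a countable group $\Lambda$ act nonsingularly on $X$, and let
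$c\colon\Lambda\to\R$ be a homomorphism. Then $\Lambda$ acts on
$X\times\R$ by $\lambda(p,x)=(\lambda p,x+c(\lambda))$. The
\emph{Mackey range} of $c$ is the flow on
$L^\infty(X\times\R)^\Lambda$ given by translations in $x$. The
Mackey range of a real cocycle $c$ on a countable nonsingular
equivalence relation is defined in the same way, using the relation
$(p,x)\sim(p',x+c(p',p))$. It does not change if we add a coboundary
to $c$, or restrict to a set that meets almost every class. Its fixed
point algebra is the algebra of invariant functions on~$X$.

\begin{lemma}\label{extension}
Let $\pi\colon\Gamma\to\Lambda$ be a surjective homomorphism of
countable groups. Suppose that $\Gamma$ acts nonsingularly on
$X\times X'$, that the projection onto $X$ is equivariant, and that
$\ker\pi$ acts through an ergodic action on $X'$ alone. Then $c$ and
$c\circ\pi$ have the same Mackey range.
\end{lemma}

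\begin{proof}
A function on $X\times X'\times\R$ is $\ker\pi$-invariant exactly
when it does not depend on the second variable. On such functions
$\Gamma$ acts through $\Lambda$.
\end{proof}

The lemma applies in particular to the action of $\Lambda\times\Z$ on
$X\times\F_2^{\Lambda\times\Z}$, where the group acts on the second
factor by shifts. This action is essentially free. We call it the
\emph{Bernoulli extension} of the given action.

The flow of weights of a von Neumann algebra is the restriction of
the dual action to the centre of its continuous core. If $\Lambda$
acts essentially freely on $(X,\mu)$ and
$\mu(\lambda E)=\theta(\lambda)\mu(E)$ for all measurable sets $E$,
then the flow of weights of $L^\infty(X)\rtimes\Lambda$ is the Mackey
range of $\log\theta$, see~\cite{con-tak}
and~\cite[Section~XIII.2]{tak}. Conventions in the literature differ
by a reversal of time, which is immaterial here, as we shall realize
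all flows. We use the classification of injective algebras in the
following form.

\begin{theorem}[\cite{con,kri,haa}]\label{classification}
Two injective von Neumann algebras with no finite and no type~{\rm I}
direct summands are isomorphic if their flows of weights are
conjugate.
\end{theorem}

The cited papers treat factors, and the general case follows by
reduction theory. Indeed, the central decomposition of the algebra
corresponds to the ergodic decomposition of its flow of
weights~\cite{sut0}, and almost all fibres are injective factors of
type II$_\infty$ or~III. A conjugacy of the flows thus identifies the
centres in such a way that almost all corresponding fibres are
isomorphic, and then~\cite[Theorem~IV.8.28]{tak} applies.

\subsection{Prescribing the modular function}
Let $2^\Z3^\Z$ denote the subgroup of $\Q^*_+$ generated by $2$
and~$3$. The next proposition frees us from controlling either the
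stabilizers of a linear action or its effect on Haar measure.

\begin{proposition}\label{reduction}
Let $\Lambda$ be a countable metabelian group acting by continuous
automorphisms on a locally compact abelian group $W$. Assume that
$2W=0$ and that $W$ has a compact open subgroup $W^0$. Let
$\theta\colon\Lambda\to2^\Z3^\Z$ be a homomorphism. Then there is a
totally disconnected group $G$ of the form described in
Section~\ref{affine} such that \enu{i} $G$ is solvable of derived
length at most three; \enu{ii} $L(G)$ is injective and has no finite
and no type~{\rm I} direct summand; \enu{iii} the flow of weights of
$L(G)$ is the Mackey range of $\log\theta$ for the action of
$\Lambda$ on $W$.
\end{proposition}

\begin{proof}
An element $\lambda$ multiplies the Haar measure of $W$ by
$$
\delta(\lambda)=\frac{[\lambda W^0:\lambda W^0\cap W^0]}
{[W^0:\lambda W^0\cap W^0]},
$$
which is a power of $2$. Let $H$ be the group of upper triangular
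matrices in $\operatorname{GL}_2(\Q)$, acting on
$E=\Q_2^2\times\Q_3^2$. If $\det h\in2^\Z3^\Z$, then $h$ multiplies
the Haar measure of $E$ by $(\det h)^{-1}$. Put
$$
\Gamma=\{(\lambda,h)\in\Lambda\times H\mid
\det h=\delta(\lambda)\theta(\lambda)^{-1}\}.
$$
This is a metabelian group, and $(\lambda,h)$ multiplies the Haar
measure of $W\times E$ by $\theta(\lambda)$. The projection
$\Gamma\to\Lambda$ is onto, with kernel
$H^1=H\cap\operatorname{SL}_2(\Q)$. By weak approximation $H^1$ is
dense in the group of upper triangular matrices in
$\operatorname{SL}_2(\Q_2)\times\operatorname{SL}_2(\Q_3)$. The
latter group has an orbit of full measure in $E$, so $H^1$ acts
ergodically on~$E$.

Now pass to the Bernoulli extension, that is, put
$$
\tilde\Lambda=\Gamma\times\Z,\qquad
\tilde W=W\times E\times\F_2^{\tilde\Lambda}.
$$
The group $\tilde\Lambda$ acts on $\tilde W$ by automorphisms, and
the quotient of $\tilde W$ by the compact open subgroup
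$W^0\times\Z_2^2\times\Z_3^2\times\F_2^{\tilde\Lambda}$ is torsion.
Let $G$ be the semidirect product of the dual of $\tilde W$
by~$\tilde\Lambda$. Then (i) holds, and
$L(G)\cong L^\infty(\tilde W)\rtimes\tilde\Lambda$ is injective. The
action is essentially free and scales Haar measure by $\theta$, so
two applications of Lemma~\ref{extension} give (iii).

A type~I summand of the crossed product would give a nonnull subset
of $\tilde W$ with pairwise disjoint translates. This is excluded by
Poincar\'e recurrence, because $\Z$ preserves a probability measure
in the Haar measure class. A finite summand would give a nonzero
finite invariant measure on $\tilde W$ that is absolutely continuous.
Its image on $E$ would have an $H^1$-invariant, hence constant,
density, which is impossible as $E$ has infinite Haar measure. This
proves (ii).
\end{proof}

\bigskip

\section{Combinatorial models of flows}\label{models}

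In this section we bring an arbitrary flow into a form that can be
reproduced by linear algebra. For ergodic flows, which suffice for
the results on factors, the group $Z$ below can be taken to be zero.

\subsection{Parameter systems}
We first need linear models for the fixed point algebra of a flow.

\begin{definition}
A \emph{parameter system} $(Z,B)$ consists of a compact abelian group
$Z$ with $2Z=0$ and a countable abelian group $B$ of continuous
automorphisms of $Z$, such that the $B$-invariant open subgroups form
a neighbourhood base at zero.
\end{definition}

\begin{lemma}\label{parameters}
Every abelian von Neumann algebra is isomorphic to $L^\infty(Z)^B$
for some parameter system $(Z,B)$.
\end{lemma}

\begin{proof}
For $\C^m$ take $Z=\F_2[[t]]/(t^{m-1})$, and for $\ell^\infty(\N)$
take $Z=\F_2[[t]]$. In both cases let $B$ be a countable dense
subgroup of the group of units. For $L^\infty[0,1]$ take $Z=\F_2^\N$
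and $B$ trivial. For $\C\oplus L^\infty[0,1]$ take
$Z=\F_2\times\F_2^\N$, and let $\sigma\in B=\bigoplus_\N\F_2$ act by
$(z_0,z)\mapsto(z_0,z+z_0\sigma)$. Any other abelian von Neumann
algebra is the tensor product of $\C\oplus L^\infty[0,1]$ with an
atomic algebra, and so is obtained from a product of two of these
systems.
\end{proof}

\subsection{Cocycles given by neighbouring coordinates}
Let $\cR$ be the tail equivalence relation on $\{0,1\}^\N$ with the
uniform product measure. The following lemma is well known, at least
for ergodic flows, see~\cite{aeg,gol-sin}.

\begin{lemma}\label{odometer}
Every flow is the Mackey range of a cocycle on the relation
$\id\times\cR$ on $\Sigma\times\{0,1\}^\N$, for some probability
space $\Sigma$.
\end{lemma}

\begin{proof}
Let $(F_\tau)_{\tau\in\R}$ be a nonsingular flow on $(X,\mu)$.
Restrict it to $\Q$ and put $c(\tau)=-\tau$. By continuity, the
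$\Q$-invariant functions on $X\times\R$ are invariant under
$(p,x)\mapsto(F_\tau p,x-\tau)$ for all real $\tau$, so they are the
functions of $F_xp$. Thus the Mackey range of $c$ is $F$.

Choose an action of $\Z$ of type III$_1$ on a probability space
$(X',\mu')$. The Maharam extension of the product action of
$\Q\times\Z$ is an action on $X\times X'\times\R$ preserving
$\mu\times\mu'\times e^{-x}dx$, in which $\Z$ acts ergodically on
$X'\times\R$. Pass to its Bernoulli extension. We obtain an
essentially free measure preserving action of a countable abelian
group, and by Lemma~\ref{extension} the cocycle defined by $c$ on its
orbit relation still has Mackey range $F$.

The set $\{0\le x\le1\}$ has finite measure and meets almost every
orbit. It is invariant under the copy of $\Z$ added in the Bernoulli
extension, so the restriction of the orbit relation to it has
infinite classes. This restriction is hyperfinite by~\cite{cfw}. By
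Dye's theorem~\cite{dye}, a hyperfinite relation with infinite
classes that preserves a probability measure is isomorphic to
$\id\times\cR$ on $\Sigma\times\{0,1\}^\N$, where $\Sigma$ is its
space of ergodic components.
\end{proof}

By a \emph{model} we shall mean a parameter system $(Z,B)$ together
with the following data for each $n\ge1$: \enu{i} a field $S_n$ with
$2^{m_n}$ elements, where $m_n\ge n$ and $m_n$ divides $m_{n+1}$;
\enu{ii} a number $r_n\in2^\Z3^\Z$, whose logarithm we denote by
$\rho_n$; \enu{iii} a quotient $Z_n$ of $Z$ by a $B$-invariant open
subgroup, and a function
$f_n\colon Z_n\times S_n\times S_{n+1}\to\Z$ that is $B$-invariant in
the first variable.

\smallskip

We also view $f_n$ as a function of $z\in Z$. Give
$\Omega=\prod_nS_n$ the uniform product measure, and let
$\cA_n\subset L^\infty(Z\times\Omega\times\R)$ be the algebra of
functions of the variables
\begin{equation}\label{variables}
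z,\qquad (s_j)_{j>n},\qquad
x-\sum_{j\le n}\rho_jf_j(z,s_j,s_{j+1}).
\end{equation}
The \emph{flow of the model} is the flow on $(\bigcap_n\cA_n)^B$
given by translations in~$x$.

\begin{proposition}\label{model}
Every flow is conjugate to the flow of a model.
\end{proposition}

\begin{proof}
Let $\Sigma$ and $c$ be given by Lemma~\ref{odometer}. Using
Lemma~\ref{parameters}, identify functions on $\Sigma$ with
$B$-invariant functions on $Z$, and write the cocycle as
$c(z;\omega',\omega)$. Since $\log2$ and $\log3$ are rationally
independent, we can choose $r_n$ such that $0<\rho_n\le2^{-n}$.

For $\omega\in\{0,1\}^\N$ let $\omega^{(l)}$ be the result of
replacing its first $l$ digits by zeros. We choose the numbers $m_n$
inductively, starting with $m_1=1$. Put $l_0=0$ and
$l_n=m_1+\dots+m_n$, and regard the block of digits in positions
$l_{n-1}+1,\dots,l_n$ as an element $s_n\in S_n$ by means of any
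bijection. Once $m_1,\dots,m_n$ are known, so is the function
$$
h_n(z,\omega)=c(z;\omega^{(l_{n-1})},\omega^{(l_n)}).
$$
It is $B$-invariant and does not depend on the first $l_{n-1}$
digits. Truncating it and taking conditional expectations, we can
approximate it in measure by functions with the same two properties
that depend only on finitely many digits and on a quotient of $Z$ by
a $B$-invariant open subgroup. We then round the values to multiples
of $\rho_n$. This gives $Z_n$, a multiple $m_{n+1}\ge n+1$ of $m_n$,
and a function $f_n$ as in (iii) such that
$$
|h_n(z,\omega)-\rho_nf_n(z,s_n,s_{n+1})|\le2^{1-n}
$$
outside a set of measure $2^{-n}$. By the Borel-Cantelli lemma the
series $b=\sum_n(h_n-\rho_nf_n)$ converges almost everywhere.

If $\omega$ and $\omega'$ agree beyond position $l_N$, then
$\omega^{(l_N)}=\omega'^{(l_N)}$, and the cocycle identity gives
$$
c(z;\omega',\omega)=\sum_n\bigl(h_n(z,\omega')-h_n(z,\omega)\bigr),
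$$
the terms with $n>N$ being zero. So $c$ differs by the coboundary of
$b$ from the cocycle
$$
\sum_n\rho_n\bigl(f_n(z,s'_n,s'_{n+1})-f_n(z,s_n,s_{n+1})\bigr).
$$
In the skew product defined by this cocycle, two points are related
by a change of $s_1,\dots,s_n$ exactly when the
variables~\eqref{variables} agree at them. Hence its Mackey range is
the flow of the model.
\end{proof}

\bigskip

\section{Spaces of polynomials and their symmetry groups}
\label{polynomials}

\subsection{Polynomials over one local field}\label{local}
Let $k=\F_q((t))$, with valuation $v$ and ring of integers $\OO$, and
let $d\ge2$. Call $\xi\in k^d$ \emph{primitive} if
$\xi\in\OO^d\setminus t\OO^d$. Its reduction modulo $t$ then defines
a point $\bar\xi\in\PP^{d-1}(\F_q)$. For $N\ge1$ let $Y$ be the space
of homogeneous polynomials of degree $N$ on $k^d$.

\begin{lemma}\label{lattice}
For every function $g\colon\PP^{d-1}(\F_q)\to\Z$ one can choose $N$
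such that
$$
Y^0=\{y\in Y\mid v(y(\xi))\ge g(\bar\xi)\text{ for all primitive }\xi\}
$$
is a compact open $\OO$-submodule of $Y$, and evaluation at any
primitive vector $\xi$ maps $Y^0$ onto $t^{g(\bar\xi)}\OO$.
\end{lemma}

\begin{proof}
Since $k$ is infinite, the supremum of $|y(\xi)|$ over the primitive
vectors is a norm on $Y$. The submodule $Y^0$ is bounded in this norm
and contains a ball, so it is compact and open for every $N$.

For distinct points $p,p'\in\PP^{d-1}(\F_q)$ choose a linear form
over $\F_q$ that vanishes at $p'$ but not at $p$. Let $e_p$ be the
product of these forms over all $p'\ne p$. The polynomials $e_p$ have
a common degree. For primitive $\xi$ we have $v(e_p(\xi))=0$ if
$\bar\xi=p$, and $v(e_p(\xi))\ge1$ otherwise. Fix an integer
$J>\max g-\min g$, let $N$ be the degree of the $e_p^J$, and put
$$
y=\sum_pt^{g(p)}e_p^J.
$$
At a primitive vector $\xi$ the term with $p=\bar\xi$ has valuation
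$g(\bar\xi)$, and all other terms have larger valuation. So
$v(y(\xi))=g(\bar\xi)$. Thus $\OO y\subset Y^0$, and evaluation at
$\xi$ maps $\OO y$ onto $t^{g(\bar\xi)}\OO$.
\end{proof}

We shall also need linear transformations of the pairs $(\xi,y)$ that
preserve $\xi$ and the value $y(\xi)$, but nothing else about $y$.
Let $\cN$ be the space of $k$-linear maps $\phi\colon k^d\to Y$ such
that the polynomial $\phi(\xi)$ vanishes at $\xi$ for every
$\xi\in k^d$. Let $\cN'\subset\cN$ consist of the maps whose matrices
in the standard and monomial bases have entries in $\F_q(t)$.

\begin{lemma}\label{shears}
The countable subgroup $\cN'$ is dense in $\cN$. For every $\xi\ne0$
we have
$$
\{\phi(\xi)\mid\phi\in\cN\}=\{y\in Y\mid y(\xi)=0\}.
$$
\end{lemma}

\begin{proof}
The space $\cN$ is defined by linear equations with coefficients in
the prime field, which gives the first claim. For the second, let
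$X_1,\dots,X_d$ be the coordinate functions and choose $i$ with
$\xi_i\ne0$. The form $X_i$ and the forms $\xi_iX_j-\xi_jX_i$,
$j\ne i$, are a basis of the linear forms. Hence any $y\in Y$ can be
written as
$$
y=cX_i^N+\sum_{j\ne i}(\xi_iX_j-\xi_jX_i)h_j,
$$
with $c\in k$ and $h_j$ homogeneous of degree $N-1$. If $y(\xi)=0$,
then $c=0$. So $y=\phi(\xi)$ for the map
$\phi(\zeta)=\sum_{j\ne i}(\zeta_iX_j-\zeta_jX_i)h_j$, which belongs
to $\cN$. The opposite inclusion holds by definition.
\end{proof}

\subsection{The linear action attached to a model}\label{action}
Fix a model and embeddings $S_1\subset S_2\subset\cdots$. Put
$$
k_n=S_n((t)),\qquad\OO_n=S_n[[t]],\qquad k_n'=S_n(t).
$$
All these fields carry the valuation $v$ with $v(t)=1$. Consider the
vector space
$$
A_n=(Z_n\otimes_{\F_2}k_{n+1})\oplus k_{n+1}^2\oplus k_{n+1}^2,
$$
with coordinates determined by a basis of $Z_n$ over $\F_2$. Define a
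function $g_n$ on the corresponding projective space over $S_{n+1}$
as follows. On a line spanned by a vector $(z,a,b,a',b')$ with
$z\in Z_n$, $a,b\in S_n$, $a',b'\in S_{n+1}$ and $bb'\ne0$, let its
value be
\begin{equation}\label{gn}
f_n(z,a/b,a'/b').
\end{equation}
On all other lines let it be zero. This is well defined: the
coordinates of $z$ are $0$ or $1$, so $z$ is determined by which of
them vanish. Let $Y_n\supset Y_n^0$ be the space of polynomials on
$A_n$ and the lattice given by Lemma~\ref{lattice} for $g_n$, and let
$\cN_n\supset\cN'_n$ be as in Lemma~\ref{shears}. The group $B$ acts
on the first summand of $A_n$ by matrices over $\F_2$ and preserves
$g_n$. Therefore it preserves $Y_n^0$.

Put $W_n=k_n^2\times Y_n$ and $W_n^0=\OO_n^2\times Y_n^0$, and form
the restricted product
$$
W=Z\times\prod_{n\ge1}(W_n:W_n^0).
$$
This is a locally compact abelian group with $2W=0$, and
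$Z\times\prod_nW_n^0$ is a compact open subgroup. We write its
elements as $w=(z,w_1,w_2,\dots)$ with $w_n=(a_n,b_n,y_n)$. Denoting
by $z_n$ the image of $z$ in $Z_n$, we define
$$
\xi_n(w)=(z_n,a_n,b_n,a_{n+1},b_{n+1})\in A_n,\qquad
\Phi_n(w)=y_n(\xi_n(w))\in k_{n+1}.
$$
The map $\xi_n$ is additive and continuous. The functions $\Phi_n$
take over the role of the local determinants in~\cite{LLN}.

Let $T=\bigoplus_n\bigl((k_n')^*\times(k_n')^*\times(k_{n+1}')^*\bigr)$.
An element $(\sigma,(\alpha_n,\beta_n,\gamma_n)_n)$ of $B\times T$
acts on $W$ by
$$
z\mapsto\sigma z,\qquad
(a_n,b_n,y_n)\mapsto(\alpha_na_n,\ \beta_nb_n,\ \gamma_n\,y_n\circ D_n^{-1}),
$$
where
$D_n=\sigma\oplus\operatorname{diag}(\alpha_n,\beta_n,\alpha_{n+1},\beta_{n+1})
\in\operatorname{GL}(A_n)$. This is a continuous automorphism, since
it preserves $W_n^0$ for all but finitely many $n$. It transforms
$\xi_n(w)$ into $D_n\xi_n(w)$.

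Next, an element $(\phi_n)_n$ of $\bigoplus_n\cN_n'$ acts on $W$ by
$$
y_n\mapsto y_n+\phi_n(\xi_n(w)),
$$
leaving the other coordinates unchanged. Conjugation by the above
element of $B\times T$ replaces $\phi_n$ by the map
$\xi\mapsto\gamma_n\,\phi_n(D_n^{-1}\xi)\circ D_n^{-1}$, which again
lies in $\cN_n'$. We thus have an action by automorphisms of the
countable metabelian group
$$
\Lambda=\Bigl(\bigoplus_n\cN_n'\Bigr)\rtimes(B\times T)
$$
on $W$. Regarding $\gamma_n$ as a character of $\Lambda$, we have
\begin{equation}\label{relative}
\Phi_n(\lambda w)=\gamma_n(\lambda)\Phi_n(w)
\qquad\text{for }\lambda\in\Lambda\text{ and }w\in W.
\end{equation}
Finally, define a homomorphism $\theta\colon\Lambda\to2^\Z3^\Z$ by
\begin{equation}\label{theta}
\theta(\lambda)=\prod_nr_n^{v(\gamma_n(\lambda))}.
\end{equation}

\subsection{Typical values of the functions $\Phi_n$}
For almost every $w\in W$ we have $b_n\ne0$ for all $n$. Then
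$y\mapsto y(\xi_n(w))$ is a nonzero linear functional on $Y_n$, so
also $\Phi_n(w)\ne0$ almost everywhere. Let $s_n\in S_n$ be the
constant term of the Laurent series $a_n/b_n$, and put
$$
\eta_n=(a_n-s_nb_n,\ b_n,\ y_n),\qquad
\varepsilon_n(w)=v(\Phi_n(w))-f_n(z,s_n,s_{n+1}).
$$
The pair $(s_n,\eta_n)$ and the coordinate $w_n$ determine each
other, and $\varepsilon_n$ depends only on $z$, $w_n$ and $w_{n+1}$.

\begin{lemma}\label{typical}
There is a probability measure $\nu$ on $W$, equivalent to Haar
measure, such that \enu{i} the variables
$z,s_1,s_2,\dots,\eta_1,\eta_2,\dots$ are independent, and $z$ and
the $s_n$ are uniformly distributed; \enu{ii} for almost every $w$ we
have $\varepsilon_n(w)=0$ for all but finitely many $n$.
\end{lemma}

\begin{proof}
Choose probability measures $\nu_n'$ on $k_n^2$ and $\nu_n''$ on
$Y_n$ that are equivalent to Haar measure, are proportional to it on
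$\OO_n^2$ and $Y_n^0$ respectively, and give these subgroups mass at
least $1-2^{-n}$. By averaging we may assume that $\nu_n'$ is
invariant under the finite group of maps $(a,b)\mapsto(a+cb,b)$,
$c\in S_n$. Let $\nu$ be the product of the normalized Haar measure
of $Z$ and the measures $\nu_n'\times\nu_n''$. By the Borel-Cantelli
lemma $\nu$ is carried by $W$. It is equivalent to Haar measure on
each of the open subgroups
$Z\times\prod_{j\le n}W_j\times\prod_{j>n}W_j^0$, hence on their
union $W$. The map defined by $c\in S_n$ adds $c$ to $s_n$ and does
not change $\eta_n$, and (i) follows.

Outside a set of measure at most $5\cdot2^{-n}$, we have
$y_n\in Y_n^0$, the coordinates $a_n,a_{n+1}$ are integral, and
$b_n,b_{n+1}$ are units. On this event $\xi_n(w)$ is primitive, and
by~\eqref{gn} the value of $g_n$ at its reduction is
$f=f_n(z,s_n,s_{n+1})$. Conditionally on this event and on
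$\xi_n(w)$, the polynomial $y_n$ is uniformly distributed on $Y_n^0$.
By Lemma~\ref{lattice} the value $\Phi_n(w)$ is then uniformly
distributed on $t^f\OO_{n+1}$, so its valuation differs from $f$ with
probability $2^{-m_{n+1}}$. Hence
$\nu(\varepsilon_n\ne0)\le6\cdot2^{-n}$, and the Borel-Cantelli lemma
gives (ii).
\end{proof}

\bigskip

\section{Realization of injective algebras}\label{realization}

\subsection{The Mackey range of $\log\theta$}
We keep the notation of the previous section and let $\Lambda$ act on
$W\times\R$ by
$\lambda(w,x)=(\lambda w,x+\log\theta(\lambda))$. We first treat
finitely many local components. Let
$\Lambda_n\subset(\bigoplus_j\cN_j')\rtimes T$ be the subgroup of
elements whose components with index $j>n$ are trivial, and put
$$
x_n=x-\sum_{j\le n}\rho_j\,v(\Phi_j(w)).
$$

\begin{lemma}\label{finite}
The algebra $L^\infty(W\times\R)^{\Lambda_n}$ consists of the
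functions of $z$, $(w_j)_{j>n}$ and $x_n$.
\end{lemma}

\begin{proof}
By~\eqref{relative} and~\eqref{theta} the function $x_n$ is
$\Lambda_n$-invariant. So if we use $x_n$ as a coordinate in place of
$x$, then $\Lambda_n$ changes only $w_1,\dots,w_n$. By Fubini's
theorem it is enough to show that, for fixed $z$, $a_{n+1}$ and
$b_{n+1}$, it acts ergodically on $W_1\times\dots\times W_n$.

Replacing the fields $k_j'$ by $k_j$ and the groups $\cN_j'$ by
$\cN_j$ in the definition of $\Lambda_n$, we get a locally compact
group $\bar\Lambda_n$. It contains $\Lambda_n$ as a dense subgroup by
Lemma~\ref{shears}, and acts continuously on
$W_1\times\dots\times W_n$ by affine transformations. The induced
action on $L^\infty$ is weak$^*$ continuous, so the two groups have
the same invariant functions. It therefore suffices to check that
$\bar\Lambda_n$ is transitive on the set of full measure where $a_j$,
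$b_j$ and $\Phi_j$ are nonzero for all $j\le n$.

Take two points of this set. Using the $\alpha_j$ and $\beta_j$ we
can arrange that $a_j=b_j=1$ at both points for $j\le n$. They then
have the same vectors $\xi_j$, and these are nonzero. Using the
$\gamma_j$ we can further arrange that $\Phi_j=1$ at both. The two
values of $y_j$ now differ by a polynomial vanishing at $\xi_j$. By
Lemma~\ref{shears} an element of $\prod_{j\le n}\cN_j$ maps one point
to the other.
\end{proof}

\begin{proposition}\label{range}
The Mackey range of $\log\theta$ for the action of $\Lambda$ on $W$
is conjugate to the flow of the model.
\end{proposition}

\begin{proof}
By Lemma~\ref{typical}(ii) the sum in
$$
x'=x-\sum_{j\ge1}\rho_j\varepsilon_j(w)
$$
has finitely many nonzero terms almost everywhere. By
Lemma~\ref{typical}(i) the coordinates $(z,s,x',\eta)$ identify
$W\times\R$, with its measure class, with the product of
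$Z\times\Omega\times\R$ and the probability space of the independent
variables $\eta_j$. Translations in $x$ become translations in $x'$.
We have
$$
x'-\sum_{j\le n}\rho_jf_j(z,s_j,s_{j+1})
=x_n-\sum_{j>n}\rho_j\varepsilon_j(w),
$$
and the last sum depends only on $z$ and $(w_j)_{j>n}$. So
Lemma~\ref{finite} says that
\begin{equation}\label{tensor}
L^\infty(W\times\R)^{\Lambda_n}=\cA_n\mathbin{\bar\otimes}\mathcal B_n,
\end{equation}
where $\cA_n$ is taken in the variables $(z,s,x')$, and
$\mathcal B_n$ is the algebra of functions of $(\eta_j)_{j>n}$.

A function that is invariant under all the groups $\Lambda_n$ is
thus, for almost every fixed $(z,s,x')$, a tail function of the
$\eta_j$. By Kolmogorov's zero-one law it does not depend on $\eta$,
and then by~\eqref{tensor} it lies in every $\cA_n$. Conversely,
every element of $\bigcap_n\cA_n$ is invariant under all the
$\Lambda_n$.

The group $\Lambda$ is generated by $B$ and the $\Lambda_n$. An
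element $\sigma\in B$ sends $z$ to $\sigma z$. It preserves $x$ and
all the functions $s_j$, $\Phi_j$ and $f_j$, and therefore also $x'$.
Hence $L^\infty(W\times\R)^\Lambda=(\bigcap_n\cA_n)^B$.
\end{proof}

\subsection{The von Neumann algebras of solvable groups}
The preceding results combine to give the following.

\begin{theorem}\label{algebras}
Let $M$ be an injective von Neumann algebra with separable predual
that has no finite and no type~{\rm I} direct summand. Then
$M\cong L(G)$ for a second countable totally disconnected locally
compact group $G$ that is solvable of derived length at most three.
\end{theorem}

\begin{proof}
By Proposition~\ref{model} the flow of weights of $M$ is the flow of
a model. Let $W$, $\Lambda$ and $\theta$ be attached to this model as
in Section~\ref{action}, and let $G$ be the group given by
Proposition~\ref{reduction}. Then $L(G)$ is injective and has no
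finite and no type~I summand. By Proposition~\ref{range} its flow of
weights is conjugate to that of $M$. So $L(G)\cong M$ by
Theorem~\ref{classification}.
\end{proof}

For factors this leads to a complete answer.

\begin{theorem}\label{factors}
For a factor $M$ with separable predual the following are equivalent:
\enu{i} $M\cong L(G)$ for a second countable amenable locally compact
group $G$; \enu{ii} $M\cong L(G)$ for a second countable totally
disconnected locally compact group $G$ that is solvable of derived
length at most three; \enu{iii} $M$ is injective and is not
isomorphic to $\operatorname{Mat}_n(\C)$ for any $n\ge2$.
\end{theorem}

\begin{proof}
Solvable groups are amenable, so (ii) implies (i). If (i) holds, then
$M$ is injective. If in addition $M$ is finite dimensional, then $G$
is finite, since the operators of left translation are linearly
independent. The trivial representation then gives a one dimensional
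summand, so $M=\C$. Thus (i) implies (iii).

Assume (iii). Factors of types II$_\infty$ and III are covered by
Theorem~\ref{algebras}. There remain $\C$, the factor of type
I$_\infty$ and the injective factor of type II$_1$. These are the
algebras of the trivial group, of $\Q_2\rtimes\Q_2^*$ and of the
lamplighter group $(\Z/2\Z)\wr\Z$, respectively.
\end{proof}

\begin{corollary}\label{hecke}
Every injective factor of type~{\rm III} with separable predual is
isomorphic to $L(P,P_0)$ for a Hecke pair $(P,P_0)$ in which $P$ is
countable and solvable of derived length at most three, and $P_0$ is
abelian.
\end{corollary}

\begin{proof}
The group $G$ constructed in Theorem~\ref{algebras} is of the form
considered in Section~\ref{affine}. For the pair $(P,P_0)$ defined
there, $L(P,P_0)$ is a nonzero corner of $L(G)$ by~\eqref{corner}. A
factor of type~III with separable predual is isomorphic to each of
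its nonzero corners.
\end{proof}

\begin{remark}\mbox{\ }
\enu{i} The classification of injective factors is used only at the
last step. Without it, Propositions~\ref{reduction}, \ref{model}
and~\ref{range} show that every nonsingular flow is the associated
flow of an essentially free action of a countable metabelian group by
automorphisms of a locally compact abelian group with Haar measure.
\enu{ii} By~\cite{con-woo} there are ergodic flows that are not
approximately transitive. For these we obtain solvable groups, and
Hecke pairs, whose factors are not infinite tensor products of
factors of type~I. It is the dependence of $f_n$ on both $s_n$ and
$s_{n+1}$ that makes this possible.
\enu{iii} Theorem~\ref{algebras} shows that the central decomposition
of the regular representation of a solvable group can be any
measurable field of injective factors of types II$_\infty$ and~III.
It does not describe the nonfactorial group algebras that have a
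finite or a type~I summand. In particular, we do not know whether
$B(\ell^2)\oplus M$ is a group algebra for every injective factor $M$
of type~III.
\end{remark}

\bigskip

\end{document}
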